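\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\HC}{\mathbb H_{\mathbb C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\qed}{\hfill$\Box$}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}

\begin{document}

\title{\sc Volume and entropy rigidity of negatively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
We prove a sharp volume comparison for complete, simply connected K\"ahler manifolds $X$ with curvature $K_X\le -1$. An analytic subset of dimension $k\ge2$ passing through the centre of a ball of radius $R$ has, in that ball, volume at least $\frac{\pi^k}{k!}\sinh^{2k}R$, with equality only if it is totally geodesic and complex hyperbolic there. In particular, G\"unther's inequality holds with complex hyperbolic space as the model, although nothing more is assumed of the holomorphic sectional curvature. We obtain the same improvement of Cheng's eigenvalue comparison. We also show that a quotient of $X$ containing a compact $k$-dimensional subvariety has critical exponent at least $2k$, and we determine the case of equality.
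\bigskip

\section{Introduction}

Comparison with a space of constant curvature is one of the oldest tools in negative curvature. In a complete, simply connected $n$-manifold with $K\le-1$, every ball has at least the volume of the ball of the same radius in $\mathbb H^n$ (G\"unther \cite{gunther}), and at least its first Dirichlet eigenvalue (Cheng \cite{cheng}). The bottom of the spectrum is at least $(n-1)^2/4$ (McKean \cite{mckean}), and minimal submanifolds satisfy a monotonicity formula modelled on $\mathbb H^n$ (Anderson \cite{anderson}).

For a K\"ahler manifold of complex dimension $m\ge2$, the space $\mathbb H^{2m}$ is the wrong model, since it is not K\"ahler. The natural one is the complex hyperbolic space $\HC^m$, normalized so that $-4\le K\le-1$. Under {\em lower} curvature bounds, comparison with complex space forms is well developed: see \cite{liwang}, \cite{ledwang}, \cite{liu}, \cite{nizheng} and the recent volume estimates in \cite{datar}, \cite{gezhang}.

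Under the {\em upper} bound $K\le-1$, the problem is to show that $\HC^m$ is still extremal. The difficulty is that Rauch's theorem gives the principal curvature $\coth r$ for a sphere of radius $r$ in every direction, whereas the model has $2\coth 2r$ in the direction $J\nabla r$. Thus the classical argument yields the growth rate $2m-1$ instead of $2m$. Cho and Choi \cite{chochoi} observe that the spectral bound coming from K\"ahler hyperbolicity is even weaker than McKean's, and ask whether it can be sharpened by a K\"ahler version of Rauch's theorem.\footnote{For bounded symmetric domains, a sharp bound in terms of the holomorphic sectional curvature is proved in \cite{ccl}.}

We solve the comparison problem for volumes and for the first eigenvalue. The volume comparison holds for all subvarieties except curves.

\begin{theorem}\label{thmvolume}
Let $X$ be a complete, simply connected K\"ahler manifold with $K_X\le-1$. Let $o\in X$, and let $Z\subset X$ be a closed analytic subset of pure dimension $k\ge2$. Then
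$$R\longmapsto \frac{\vol\big(Z\cap B(o,R)\big)}{\sinh^{2k}R}$$
is nondecreasing. If $o\in Z$, then for every $R>0$
$$\vol\big(Z\cap B(o,R)\big)\ \ge\ {\rm mult}_o(Z)\,\frac{\pi^k}{k!}\,\sinh^{2k}R,$$
and this volume equals $\frac{\pi^k}{k!}\sinh^{2k}R$ if and only if $Z\cap B(o,R)$ is a totally geodesic submanifold isometric to a ball of radius $R$ in $\HC^k$.
\end{theorem}

For $Z=X$ this is the K\"ahler form of G\"unther's inequality, with its equality case. For $X=\HC^m$ the estimate is due to Hwang and To \cite{hwangto}, whose proof uses the explicit potential of the symmetric metric. In variable curvature, Anderson's formula only gives the growth rate $2k-1$. The restriction $k\ge2$ is necessary, as one sees by taking for $Z=X$ the plane of curvature $-1$.

\begin{theorem}\label{thmspectrum}
Let $X$ be a complete, simply connected K\"ahler manifold of complex dimension $m\ge2$ with $K_X\le-1$. The first Dirichlet eigenvalue of any ball of radius $R$ in $X$ is at least that of the ball of radius $R$ in $\HC^m$. Equality holds if and only if the two balls are isometric.
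\end{theorem}

Letting $R\to\infty$, we see that the spectrum of $X$ lies in $[m^2,\infty)$, which is the optimal form of the estimate asked for in \cite{chochoi}.

The monotonicity formula has a remainder term, and this leads to an entropy rigidity theorem. For a discrete group $\Gamma$ of isometries of $X$, write
$$\delta_\Gamma=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma \mid d(o,\gamma o)\le R\}$$
for its critical exponent.

\begin{theorem}\label{thmentropy}
Let $\bar X=\Gamma\backslash X$ be a complete K\"ahler manifold with $K_{\bar X}\le-1$, where $X$ is its universal covering. Assume that $\bar X$ contains a nonempty compact analytic subset $\bar Z$ of pure dimension $k\ge2$. Then $\delta_\Gamma\ge 2k$. Equality holds if and only if the full preimage of $\bar Z$ in $X$ is a totally geodesic submanifold isometric to $\HC^k$.
\end{theorem}

For $X=\HC^m$, the inequality was conjectured by Dey and Kapovich \cite{deykap} and proved by Connell, McReynolds and Wang \cite{cmw}. Theorem \ref{thmentropy} also applies to non-symmetric manifolds, such as those of Mostow and Siu \cite{mostowsiu} and their coverings. For $\bar Z=\bar X$, it says that a closed K\"ahler manifold with $K\le-1$ has entropy at least its real dimension, with equality only for ball quotients. The Riemannian counterpart of this statement, with the bound $n-1$ and the model $\mathbb H^n$, is contained in \cite{bonkkleiner}.

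Our proofs never estimate the Hessian of $r$ in the direction $J\nabla r$. We use only the {\em Levi} curvature of spheres, for which Rauch's bound is already sharp. The missing direction is recovered by an integral inequality which holds on every K\"ahler manifold, whatever its curvature (Proposition \ref{prophodge}). It is a Hodge index inequality with boundary. Its proof follows the scheme by which Ros \cite{ros} derived the Heintze--Karcher inequality from Reilly's formula; for domains of $\mathbb C^m$, inequalities of this kind for Levi curvatures are due to Martino and Montanari \cite{martino}. The passage to harmonic functions is in the spirit of Fichera's duality principle \cite{fichera}. The decomposition used in \S\ref{secspectrum} is Hadamard's variational formula, cp.\ \cite{hedenmalm}.

Let us point out what we do not prove. We obtain no pointwise comparison for $\Delta r$, and we do not know whether the Cheeger constant of $X$ is always at least $2m$.
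\vspace{3mm}

{\small
{\sc Notations}.\\
We write $g$, $J$, $\omega$ for the metric, the complex structure and the K\"ahler form of $X$, with $\omega(v,Jv)=|v|^2$. We set $d^cf=-df\circ J$, so that
$$dd^cf(v,Jv)=\Hess f(v,v)+\Hess f(Jv,Jv).$$
Given $o\in X$, we put $r=d(o,\cdot)$, $B_t=\{r<t\}$ and $S_t=\{r=t\}$. The volume of a ball and the area of a sphere of radius $t$ in $\HC^k$ are
$$V_k(t)=\frac{\pi^k}{k!}\sinh^{2k}t,\qquad A_k(t)=V_k'(t)=2k\coth t\;V_k(t).$$
}

\section{Geometry of spheres in K\"ahler manifolds}

From now on, $X$ is a complete, simply connected K\"ahler manifold with $K_X\le-1$. The Hessian comparison theorem gives, on $X\setminus\{o\}$,
\begin{equation}\label{eqhess}
\Hess r\ \ge\ \coth r\,(g-dr\otimes dr).
\end{equation}
In particular, $\cosh r$ is strictly plurisubharmonic. The Busemann function $b_\xi$ of a point $\xi$ of the ideal boundary $X(\infty)$ is $C^2$ (see \cite{hih}) and satisfies $\Hess b_\xi\ge g-db_\xi\otimes db_\xi$.

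\subsection{Levi curvature}

Let $Z$ be an analytic subset of pure dimension $k\ge2$, with regular part $Z_{reg}$. Denote by $\nabla^Zr$ the projection of $\nabla r$ on $TZ_{reg}$. At a point $z\in Z_{reg}\setminus\{o\}$ where $\nabla^Zr\neq0$, the space
$$\cH=\{v\in T_zZ\mid dr(v)=d^cr(v)=0\}$$
is a complex hyperplane of $T_zZ$. We define
$$\ell={\rm trace}\big(\Hess r|_{\cH}\big),\qquad q=|\nabla^Zr|^2\;\frac{(2k-2)\coth r}{\ell},$$
where the Hessian is that of $X$, and we set $q=0$ where $\nabla^Zr=0$. By (\ref{eqhess}),
\begin{equation}\label{eqell}
\ell\ge(2k-2)\coth r,\qquad 0\le q\le|\nabla^Zr|^2\le1.
\end{equation}
The function $q$ is continuous on $Z_{reg}\setminus\{o\}$. On a regular level set of $r|_{Z_{reg}}$, with its boundary orientation and its area element $dA$, we have
\begin{equation}\label{eqforms}
\begin{aligned}
d^cr\wedge\omega^{k-1}&=(k-1)!\,|\nabla^Zr|\,dA,\\
d^cr\wedge dd^cr\wedge\omega^{k-2}&=\frac{\ell}{k-1}\;d^cr\wedge\omega^{k-1}.
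\end{aligned}
\end{equation}

The equality cases rest on two elementary lemmas, which are proved in the Appendix.

\begin{lemma}\label{lemmaflow}
Let $Z$ be a closed analytic subset, of pure dimension, of an open set $\Omega\subset X$. If a $C^1$ vector field on $\Omega$ is tangent to $Z_{reg}$, then its flow preserves $Z$ wherever it is defined.
\end{lemma}

\begin{lemma}\label{lemmamodel}
Let $E\subset T_oX$ be a complex subspace of dimension $k\ge2$. Assume that $Y=\exp_o(E)\cap B_R$ is a complex submanifold and that $q=1$ on $Y\setminus\{o\}$. Then $Y$ is totally geodesic and isometric to a ball of radius $R$ in $\HC^k$.
\end{lemma}

\subsection{A Hodge index inequality with boundary}

Let $(N,\eta)$ be a compact K\"ahler manifold of dimension $k\ge2$ with smooth boundary $S$, and assume that every component of $N$ meets $S$. Let $f$ be a smooth function near $S$, constant on $S$, with positive outward derivative. Let $\theta$ be a smooth, closed, semipositive $(1,1)$-form on $N$. Consider the top degree forms on $S$
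$$\sigma=d^cf\wedge\theta\wedge\eta^{k-2},\qquad \tau=d^cf\wedge dd^cf\wedge\eta^{k-2}.$$
If a real $(1,1)$-form $\alpha$ is semipositive on the complex tangent spaces of $S$, then $d^cf\wedge\alpha\wedge\eta^{k-2}\ge0$ on $S$. In particular $\sigma\ge0$.

\begin{proposition}\label{prophodge}
Assume that $\tau\ge\kappa\sigma$, where $\kappa$ is a measurable function on $S$ bounded below by a positive constant. Then every smooth real function $h$ on $N$ such that $dd^ch\wedge\theta\wedge\eta^{k-2}=0$ satisfies
$$\int_Nh^2\,\theta^2\wedge\eta^{k-2}\ \le\ \int_S\frac{h^2}{\kappa}\,\sigma .$$
\end{proposition}

{\bf Proof.}\\
Let $u\in C^\infty(N)$ solve the Dirichlet problem
$$dd^cu\wedge\eta^{k-1}=h\,\theta\wedge\eta^{k-1},\qquad u|_S=0,$$
which is a Poisson equation for the metric $\eta$. The eigenvalues $\beta_i$ of the form $\beta=dd^cu-h\theta$ with respect to $\eta$ have sum zero. Therefore
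\begin{equation}\label{eqHR}
\beta^2\wedge\eta^{k-2}=-\frac{\sum_i\beta_i^2}{k(k-1)}\;\eta^k\ \le\ 0 .
\end{equation}
As $u$ vanishes on $S$, there is a smooth function $\phi$ on $S$ with $du=\phi\,df$, and hence $d^cu=\phi\,d^cf$, at all points of $S$. Pulling back to $S$, we get $d^cu\wedge dd^cu=\phi^2\,d^cf\wedge dd^cf$. By Stokes' formula,
$$\int_N(dd^cu)^2\wedge\eta^{k-2}=\int_S\phi^2\tau .$$
The form $\Theta=\theta\wedge\eta^{k-2}$ is closed and of type $(k-1,k-1)$, so Green's formula applies:
$$\int_N(h\,dd^cu-u\,dd^ch)\wedge\Theta=\int_S(h\,d^cu-u\,d^ch)\wedge\Theta .$$
This gives $\int_Nh\,dd^cu\wedge\Theta=\int_Sh\phi\,\sigma$. Expanding (\ref{eqHR}) and integrating, we find
$$\int_Nh^2\theta^2\wedge\eta^{k-2}\le\int_S(2h\phi\,\sigma-\phi^2\tau)\le\int_S(2h\phi-\kappa\phi^2)\,\sigma\le\int_S\frac{h^2}{\kappa}\,\sigma. \qquad\Box$$

\section{Volume growth and rigidity}\label{secvolume}

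Let $Z$ and $o$ be as in Theorem \ref{thmvolume}, and write $V(t)=\vol(Z\cap B_t)$. The theorem is a consequence of the following more precise statement.

\begin{proposition}\label{propmono}
For $0<s<t$ we have
$$\frac{V(t)}{V_k(t)}-\frac{V(s)}{V_k(s)}\ \ge\ \int_{Z_{reg}\cap(B_t\setminus B_s)}\frac{1-q}{V_k(r)}\;d\vol .$$
\end{proposition}

Let us grant this and prove Theorem \ref{thmvolume}. Since $q\le1$, the ratio $V/V_k$ is nondecreasing. When $o\in Z$, its limit at $0$ is the Lelong number of $Z$ at $o$, which equals ${\rm mult}_o(Z)$ by Thie's theorem \cite{thie}. This gives the lower bound.

Suppose that $V(R)=V_k(R)$. Then ${\rm mult}_o(Z)=1$, so $o$ is a smooth point of $Z$. Moreover $V/V_k\equiv1$ on $(0,R]$, so Proposition \ref{propmono} forces $q=1$ on $Z_{reg}\cap B_R\setminus\{o\}$. By (\ref{eqell}), the smooth vector field $r\nabla r$ is then tangent to $Z_{reg}\cap B_R$. Its flow consists of the dilations in normal coordinates at $o$, and it preserves $Z\cap B_R$ by Lemma \ref{lemmaflow}. A cone which is smooth at its vertex is a linear subspace, so
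$$Z\cap B_R=\exp_o(T_oZ)\cap B_R .$$
This submanifold is complex and satisfies $q=1$ off $o$, because both properties hold on a dense subset. Lemma \ref{lemmamodel} concludes the proof, the converse being clear. \qed
\vspace{4mm}

{\bf Proof of Proposition \ref{propmono}.}\\
Fix $R>t$. By Hironaka's theorem (see \cite{bierstone}), finitely many blow-ups with smooth centres resolve the singularities of $Z$ over a neighbourhood of $\overline B_R$. We obtain a complex manifold $Z'$ and a proper holomorphic map $\pi:Z'\to Z\cap B_R$. Outside a nowhere dense analytic subset $\Sigma\subset Z'$, the map $\pi$ is an isomorphism onto a subset of $Z_{reg}$ of full measure. Blowing up preserves the K\"ahler property over relatively compact sets, so $Z'$ carries a K\"ahler form $\eta_0$. Set
$$f=r\circ\pi,\qquad\theta=\pi^*\omega,\qquad\eta_\varepsilon=\theta+\varepsilon\eta_0\quad(\varepsilon>0).$$

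Almost every $\rho\in(0,R)$ is a regular value of $f$ such that $\Sigma$ meets $S=\{f=\rho\}$ in a null subset of $S$. Fix such a $\rho$, and let $N=\{f\le\rho\}$. Every component of $N$ meets $S$. Indeed, on a component without boundary the plurisubharmonic function $\cosh f$ would be constant, and $\pi$ would be constant there too, because $\cosh r$ is strictly plurisubharmonic.

Let $\sigma_\varepsilon,\tau_\varepsilon$ be the forms on $S$ associated with $f,\theta,\eta_\varepsilon$, for $\varepsilon\ge0$, where for $\varepsilon=0$ we use $\theta$ in place of $\eta_\varepsilon$. By (\ref{eqhess}), we have $dd^cf\ge2\coth\rho\;\theta$ on the complex tangent spaces of $S$. Hence $\tau_\varepsilon\ge2\coth\rho\;\sigma_\varepsilon$. Define $\kappa_\varepsilon=\tau_\varepsilon/\sigma_\varepsilon$ where $\sigma_\varepsilon>0$, and $\kappa_\varepsilon=2\coth\rho$ elsewhere. Proposition \ref{prophodge}, with $h=1$, gives
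$$\int_N\theta^2\wedge\eta_\varepsilon^{k-2}\le\int_S\frac{\sigma_\varepsilon}{\kappa_\varepsilon}.$$
Let $\varepsilon\to0$. The integrands on the right are uniformly bounded, since $\kappa_\varepsilon\ge2$. By (\ref{eqforms}), they converge on $S\setminus\Sigma$ to $(k-1)\sigma_0/\ell$. Therefore
$$k!\,V(\rho)\le(k-1)!\int_{Z_{reg}\cap S_\rho}\frac{(k-1)\,|\nabla^Zr|}{\ell}\,dA,$$
that is,
$$2k\coth\rho\;V(\rho)\le\int_{Z_{reg}\cap S_\rho}\frac{q}{|\nabla^Zr|}\,dA .$$
By the coarea formula, the following inequality between measures on $(0,R)$ holds:
$$dV-2k\coth\rho\;V(\rho)\,d\rho\ \ge\ r_*\big((1-q)\vol|_{Z_{reg}}\big).$$
The left-hand side equals $V_k\,d(V/V_k)$. It remains to divide by $V_k$ and integrate over $[s,t)$. \qed

\section{Eigenvalue comparison}\label{secspectrum}

In this section $Z=X$ has dimension $m\ge2$, and $B_R^0$ denotes a ball of radius $R$ in $\HC^m$. We derive Theorem \ref{thmspectrum} from a symmetrization principle.

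\begin{proposition}\label{propsym}
Let $f\in C^\infty(\overline B_R)$ vanish on $S_R$. There is a radial function $f^*\in H_0^1(B^0_R)$ such that
$$\int_{B_R^0}|\nabla f^*|^2=\int_{B_R}|\nabla f|^2,\qquad \int_{B_R^0}(f^*)^2\ge\int_{B_R}f^2 .$$
If $\Delta f<0$ in $B_R$ and the second relation is an equality, then $q=1$ on $B_R\setminus\{o\}$.
\end{proposition}

To deduce the theorem, take for $f$ a positive first eigenfunction of $B_R$. Then
$$\lambda_1(B_R)\int f^2=\int|\nabla f^*|^2\ge\lambda_1(B_R^0)\int(f^*)^2\ge\lambda_1(B_R^0)\int f^2 .$$
If the two eigenvalues coincide, then $q=1$, and Lemma \ref{lemmamodel} applies with $E=T_oX$. \qed
\vspace{3mm}

The proof of Proposition \ref{propsym} uses the growth of harmonic functions.

\begin{lemma}\label{lemmaharm}
Let $h\in C^\infty(\overline B_t)$ be harmonic. Then, for $0<s\le t$,
$$\int_{B_s}h^2\le\frac{V_m(s)}{A_m(t)}\int_{S_t}h^2 .$$
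If $h>0$ on $S_t$ and equality holds for $s=t$, then $q=1$ on $S_t$.
\end{lemma}

{\bf Proof.}\\
Apply Proposition \ref{prophodge} on $\overline B_s$, with defining function $r$, with $\theta=\eta=\omega$ and with $\kappa=\ell/(m-1)$. By (\ref{eqforms}),
$$\int_{B_s}h^2\le\frac{m-1}{m}\int_{S_s}\frac{h^2}{\ell}=\frac{V_m(s)}{A_m(s)}\int_{S_s}q\,h^2 .$$
Since $q\le1$, this proves the case $s=t$ and the statement about equality. It also shows that $s\mapsto V_m(s)^{-1}\int_{B_s}h^2$ is nondecreasing, which gives the general case. \qed
\vspace{4mm}

{\bf Proof of Proposition \ref{propsym}.}\\
Let $F=-\Delta f$. For $0<s\le R$, let $f_s$ solve $-\Delta f_s=F$ in $B_s$, with $f_s=0$ on $S_s$; thus $f_R=f$. Transporting these problems to a fixed ball by radial dilation, we see from elliptic regularity that $f_s$ depends smoothly on $s$, up to the boundary. The derivative $h_s=\partial_sf_s$ is harmonic in $B_s$. Differentiating the boundary condition gives $h_s=-\partial_rf_s$ on $S_s$. For $x\neq o$ we have
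\begin{equation}\label{eqhadamard}
f(x)=\int_{r(x)}^Rh_s(x)\,ds .
\end{equation}
The energy ${\cal E}(s)=\int_{B_s}|\nabla f_s|^2=\int_{B_s}Ff_s$ tends to $0$ with $s$, and Green's formula gives
$${\cal E}'(s)=\int_{B_s}Fh_s=-\int_{S_s}h_s\,\partial_rf_s=\int_{S_s}h_s^2 .$$
Define
$$a(s)=\Big(\frac1{A_m(s)}\int_{S_s}h_s^2\Big)^{1/2},\qquad f^*(\rho)=\int_\rho^Ra(s)\,ds,$$
and regard $f^*$ as a radial function on $B_R^0$. Its energy is
$$\int_0^Ra^2A_m={\cal E}(R)=\int_{B_R}|\nabla f|^2 .$$
Truncating $a$ near $0$ shows that $f^*\in H^1_0(B_R^0)$.

Write $s\wedge t=\min(s,t)$. By Lemma \ref{lemmaharm} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eqkernel}
\int_{B_{s\wedge t}}|h_sh_t|\ \le\ V_m(s\wedge t)\,a(s)\,a(t).
\end{equation}
Together with (\ref{eqhadamard}), this yields
\begin{align*}
\int_{B_R}f^2&=\int_0^R\!\!\int_0^R\Big(\int_{B_{s\wedge t}}h_sh_t\Big)ds\,dt\\
&\le\int_0^R\!\!\int_0^RV_m(s\wedge t)\,a(s)\,a(t)\,ds\,dt=\int_{B^0_R}(f^*)^2 .
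\end{align*}

If equality holds, then by continuity (\ref{eqkernel}) is an equality for all $s,t$, and in particular for $s=t$. When $F>0$, the Hopf lemma gives $h_s>0$ on $S_s$. So $q=1$ on every $S_s$, by Lemma \ref{lemmaharm}. \qed

\section{Entropy rigidity}\label{secentropy}

We now prove Theorem \ref{thmentropy}. Let $Z\subset X$ be the preimage of $\bar Z$, fix $o\in Z$, and put
$$n_\Gamma(t)=\#\{\gamma\in\Gamma\mid d(o,\gamma o)\le t\}.$$
Since $\bar Z$ is compact, there is $D>0$ with $Z\subset\Gamma B_D$. By Theorem \ref{thmvolume},
\begin{equation}\label{eqcount}
V_k(t)\le V(t)\le V(D)\,n_\Gamma(t+D).
\end{equation}
Hence $\delta_\Gamma\ge2k$, and
\begin{equation}\label{eqdiv}
\sum_{\gamma\in\Gamma}e^{-2k\,d(o,\gamma o)}=\infty .
\end{equation}
If $Z$ is a totally geodesic copy of $\HC^k$, then $\Gamma$ acts on it cocompactly and $\delta_\Gamma=2k$. We assume henceforth that $\delta_\Gamma=2k$, and we identify $Z$.

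\subsection{Vanishing of the remainder}

The group $\Gamma$ is non-elementary. Indeed, it is neither finite nor cyclic hyperbolic, since $\delta_\Gamma>0$. If it were parabolic with fixed point $\xi$, it would preserve $b_\xi$. The strictly plurisubharmonic function $e^{b_\xi}$ would then descend to $\bar X$ and have a maximum on $\bar Z$, which is impossible.

We use two standard facts on non-elementary discrete groups of isometries of proper ${\rm CAT}(-1)$ spaces, cp.\ \cite[Chapter 1]{roblin}. First, the limit set $\Lambda$ is contained in every nonempty closed $\Gamma$-invariant subset of $X(\infty)$. Second, $n_\Gamma(t)\le Ce^{\delta_\Gamma t}$ for some constant $C$.

By the second fact and (\ref{eqcount}), the ratio $V/V_k$ is bounded at infinity. Proposition \ref{propmono} then gives
$$\int_{Z_{reg}\setminus B_1}(1-q)\,e^{-2kr}\,d\vol<\infty .$$
Let $q_\gamma$ be the function $q$ defined with the centre $\gamma o$ instead of $o$, so that $q_\gamma(z)=q(\gamma^{-1}z)$. For each $j\ge1$, the sets $\gamma^{-1}B_j$ have bounded overlap, and on each of them $|r-d(o,\gamma o)|\le j$. Therefore
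$$\sum_{\gamma\in\Gamma}e^{-2k\,d(o,\gamma o)}\int_{Z_{reg}\cap B_j}(1-q_\gamma)\,d\vol<\infty .$$
Comparing with (\ref{eqdiv}), we find $\gamma_j\in\Gamma$ with $d(o,\gamma_jo)\ge j$ and
\begin{equation}\label{eqdefect}
\int_{Z_{reg}\cap B_j}(1-q_{\gamma_j})\,d\vol\le\frac1j .
\end{equation}
Passing to a subsequence, we may assume that $\gamma_jo\to\xi_0\in\Lambda$. Set $r_j=d(\gamma_jo,\cdot)$. Then $\nabla r_j\to\nabla b_{\xi_0}$ uniformly on compact sets.

\subsection{The subvariety is totally geodesic}

By (\ref{eqell}) and (\ref{eqdefect}), the field $\nabla b_{\xi_0}$ is tangent to $Z_{reg}$. The set of points $\xi\in X(\infty)$ such that $\nabla b_\xi$ is tangent to $Z_{reg}$ is closed and $\Gamma$-invariant, so it contains $\Lambda$. By Lemma \ref{lemmaflow}, and because $Z\subset\Gamma B_D$, we obtain:
\begin{quote}
$(*)$ for all $z\in Z$ and $\xi\in\Lambda$, the complete geodesic through $z$ with endpoint $\xi$ lies in $Z$, and its other endpoint belongs to $\Lambda$.
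\end{quote}

Fix $z\in Z_{reg}$. The unit vectors at $z$ pointing to $\Lambda$ form a nonempty closed subset ${\cal U}$ of the unit sphere of $T_zZ$, which is homeomorphic to $\Lambda$. We claim that ${\cal U}$ is also open in this sphere.

Let $u\in{\cal U}$, and let $\xi\in\Lambda$ be the endpoint of the ray directed by $-u$. The horosphere centred at $\xi$ through $z$ is transverse to $Z$ at $z$, so near $z$ it meets $Z$ in a manifold $H$ of dimension $2k-1$. Send $y\in H$ to the other endpoint of the geodesic from $\xi$ through $y$. By $(*)$, this defines a continuous injective map $H\to\Lambda\simeq{\cal U}$, which sends $z$ to $u$. The claim follows from invariance of domain.

Thus ${\cal U}$ is the whole sphere. By $(*)$, the closed submanifold $Y=\exp_z(T_zZ)$ is contained in $Z$, and its ideal boundary is $\Lambda$. As $z\in Z_{reg}$ was arbitrary, $Z_{reg}$ is totally geodesic. The singular set of $Z$ has real dimension at most $2k-2$, so $Y$ coincides locally with $Z_{reg}$ on a dense subset of $Y$. Hence $Y$ is totally geodesic and complex. It therefore contains every geodesic with both endpoints in $\Lambda$. By $(*)$, every point of $Z$ lies on such a geodesic. We conclude that $Z=Y$.

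\subsection{The curvature of the subvariety}

We now work inside $Z$. Its curvature is bounded, by cocompactness, and $r_j$ is its intrinsic distance from $\gamma_jo$. Let $U_j$ be the shape operator of the level sets of $r_j$, and let $\cH_j$ and $\ell_j$ be the corresponding hyperplane field and trace. The operators $U_j-\coth r_j\,{\rm Id}$ are nonnegative, and uniformly bounded on each compact set for large $j$.

By (\ref{eqdefect}), we have $\ell_j\to2k-2$ in $L^1_{loc}(Z)$. A nonnegative symmetric operator $P$ satisfies $|Pe|^2\le\|P\|\langle Pe,e\rangle$. So, for an orthonormal basis $(e_i)$ of $\cH_j$, we also have $\sum_i|U_je_i|^2\to2k-2$ in $L^1_{loc}(Z)$.

Since $J$ is parallel, $\cH_j$ is parallel along the geodesics issuing from $\gamma_jo$. The trace of the Riccati equation over $\cH_j$ reads
$$\langle\nabla\ell_j,\nabla r_j\rangle+\sum_i|U_je_i|^2+\sum_iK(\nabla r_j,e_i)=0 .$$
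The first term tends to $0$ in the sense of distributions, because $\ell_j$ tends to a constant in $L^1_{loc}$, while $\nabla r_j$ and $\Delta r_j$ are locally bounded. In the limit, $\sum_iK(\nabla b_{\xi_0},e_i)=-(2k-2)$. As $K\le-1$, each term equals $-1$.

The orbit $\Gamma\xi_0$ is dense in $\Lambda=Z(\infty)$. It follows that $K(u,v)=-1$ for all unit vectors $u,v$ tangent to $Z$ with $v\perp u,Ju$. Since $-1$ is the maximum of the curvature, each such $v$ is an eigenvector of the Jacobi operator $R(\cdot,u)u$ of $Z$. Hence $\langle R(Ju,u)u,v\rangle=0$.

The derivative of $u\mapsto K(u,Ju)$ in the direction $v$ is $4\langle R(Ju,u)u,Jv\rangle=0$, and its derivative in the direction $Ju$ vanishes identically. So the holomorphic sectional curvature is constant at each point of $Z$. Its value is then four times the curvature of the totally real planes, namely $-4$. Being complete and simply connected, $Z$ is isometric to $\HC^k$. \qed

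\section{Appendix}

We give here the proofs of the two lemmas stated in \S2.
\vspace{3mm}

{\bf Proof of Lemma \ref{lemmaflow}.}\\
Let $k$ be the complex dimension of $Z$. The singular set of $Z$ has Hausdorff dimension at most $2k-2$, and the flow is locally Lipschitz. So the union of the orbits meeting the singular set has Hausdorff dimension at most $2k-1$, and its complement in $Z$ is dense.

Take $z$ in this complement. The set of times at which the orbit of $z$ lies in $Z$ is closed. It is also open, because the field is tangent to $Z_{reg}$ and the orbit avoids the singular set. So the whole orbit lies in $Z$. Since $Z$ is closed, the lemma follows by continuity of the flow. \qed
\vspace{4mm}

{\bf Proof of Lemma \ref{lemmamodel}.}\\
The radial geodesics lie in $Y$. Thus $r|_Y$ is the intrinsic distance from $o$, and its intrinsic Hessian is the restriction of $\Hess r$. The nonnegative form $\Hess r-\coth r\,(g-dr\otimes dr)$ has zero trace on $\cH$, so $\cH$ lies in its kernel.

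The orthogonal decomposition $TY=\mathbb R\nabla r\oplus\mathbb RJ\nabla r\oplus\cH$ therefore diagonalizes $\Hess r$, with eigenvalues $0$, $\lambda$ and $\coth r$, for some smooth function $\lambda$. On $Y\setminus\{o\}$ this gives
$$dd^cr=2\coth r\;\omega+(\lambda-2\coth r)\,dr\wedge d^cr .$$
As $k\ge2$, there is a unit vector $e\in\cH$. Take the exterior derivative of this identity and evaluate it on $(\nabla r,e,Je)$. We get
$$0=-\frac2{\sinh^2r}-2\coth r\,(\lambda-2\coth r),$$
that is, $\lambda=2\coth2r$.

The decomposition above is parallel along radial geodesics. So the Jacobi fields of $Y$ which vanish at $o$ are parallel fields multiplied by $\sinh r$ in the directions of $\cH$, and by $\sinh r\cosh r$ in the direction $J\nabla r$. In polar coordinates, the metric of $Y$ is thus that of $\HC^k$.

Finally, let $II$ be the second fundamental form of $Y$, which is complex bilinear. For unit tangent vectors $v,w$ with $w\perp v,Jv$, the Gauss equation gives
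$$-2=K_Y(v,w)+K_Y(v,Jw)=K_X(v,w)+K_X(v,Jw)-2|II(v,w)|^2 .$$
Since $K_X\le-1$, we have $II(v,w)=0$ for every such pair. Applying this to the pairs $(v\pm w)/\sqrt2$ and $(v\pm Jw)/\sqrt2$, we find
$$II(v,v)=II(w,w)\qquad\mbox{and}\qquad II(v,v)=II(Jw,Jw)=-II(w,w).$$
Hence $II=0$. \qed

\end{document}
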